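\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{definition}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Sc}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Optimal regularity in the Signorini problem]{Optimal regularity in the Signorini problem for curved, inhomogeneous and weakly anisotropic elastic bodies}
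\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35R35, 35B65, 74M15, 74B05, 74B20}

\begin{abstract}
We prove that solutions of the Signorini problem of linear elasticity are of class $C^{1,1/2}$ up to a curved contact surface, in every dimension. The elasticity tensor is only H\"older continuous, with exponent larger than $1/2$, and is isotropic or close to an isotropic one. In the plane the anisotropy is arbitrary. The same optimal regularity holds for equilibria with small strain in nonlinear elasticity, and in all these cases the regular part of the free boundary is a $C^1$ manifold with H\"older continuous normal. The optimal exponent was previously known for a homogeneous isotropic body with flat boundary. We adjoin the divergence of the displacement and reduce the isotropic model problem exactly to a scalar one. A blowup argument, which needs no comparison principle or monotonicity formula for the system, then transfers the sharp exponent to problems that have no such reduction.
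\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Let $\Omega\subset\R^n$, $n\ge2$, be an open set occupied by an elastic body. Let $\Sigma$ be a relatively open part of $\p\Omega$, locally a graph with $\Omega$ on one side, and let $\nu$ be its outer unit normal. An \emph{elasticity tensor} is a symmetric linear map $\C$ of $\R^{n\times n}$ which vanishes on skew matrices and is positive definite on symmetric ones. It is \emph{isotropic} if
\begin{equation}\label{iso}
\C M=\mu(M+M^T)+\lambda(\operatorname{tr}M)I,\qquad \mu>0,\quad 2\mu+n\lambda>0.
\end{equation}
Given a field of elasticity tensors $\C(x)$, a force $f$ and an initial gap $g$, a displacement $u\in H^1(\Omega;\R^n)$ solves the Signorini problem if
\begin{equation}\label{sig}
u\cdot\nu\le g\ \text{ on }\Sigma,\qquad \int_\Omega \C(x)\n u:\n\vf\ge\int_\Omega f\cdot\vf
\end{equation}
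for all $\vf\in H^1$ with compact support in $\Omega\cup\Sigma$ and $(u+\vf)\cdot\nu\le g$ on $\Sigma$. The function $\mathfrak g=g-u\cdot\nu$ is the \emph{gap}. The boundary of $\{\mathfrak g>0\}$ relative to $\Sigma$ is the \emph{free boundary}.

This model of frictionless contact is due to Signorini \cite{Si}, and Fichera \cite{Fi} proved existence. How regular the solution is has been asked ever since. The expected answer is $C^{1,1/2}$, which is the behaviour at the edge of a Hertzian contact. It was confirmed by Andersson \cite{An} for $n=3$ and by R\"uland and Shi \cite{RS2} in all dimensions, for a body which is homogeneous and isotropic and has a flat boundary. Our aim is to remove homogeneity and flatness, to go beyond isotropy, and to treat nonlinear materials.

\subsection{Main results}
Throughout, $\alpha\in(1/2,1)$ and $\gamma=\min\{\alpha,3/4\}$. Given $x_0\in\Sigma$, we consider elasticity tensors $\C_0$ of one of the following types:
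\begin{itemize}
\item[(a)] $\C_0$ is isotropic;
\item[(b)] $n\ge3$ and $\C_0$ is invariant under the rotations which fix $\nu(x_0)$;
\item[(c)] $n=2$ and $\C_0$ is arbitrary.
\end{itemize}

\begin{thrm}\label{main1}
Let $\Sigma$ be of class $C^{2,\alpha}$, let $\C\in C^{0,\alpha}(\overline\Omega)$, $g\in C^{1,\alpha}(\Sigma)$, $f\in L^\infty(\Omega)$, and let $u$ solve \eqref{sig}. Let $x_0\in\Sigma$ and let $\C_0$ be of type (a), (b) or (c). There is $\ve>0$, depending only on $\C_0$ and $\nu(x_0)$, such that if $|\C(x_0)-\C_0|\le\ve$, then $u$ is of class $C^{1,1/2}$ in a neighbourhood of $x_0$ in $\overline\Omega$.
\end{thrm}

In case (a), $\ve$ depends only on $n,\lambda,\mu$. Taking $\C_0=\C(x_0)$, we see that $u$ is $C^{1,1/2}$ up to all of $\Sigma$ for every inhomogeneous isotropic body, and for every plane body.

A free boundary point $y$ is called \emph{regular} if $\limsup_{r\to0}r^{-3/2}\sup_{\Sigma\cap B_r(y)}\mathfrak g>0$.

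\begin{thrm}\label{main2}
In the situation of Theorem \ref{main1}, the regular points near $x_0$ form a relatively open subset of the free boundary. This subset is an $(n-2)$-dimensional submanifold of $\Sigma$ of class $C^{1,\gamma-1/2}$.
\end{thrm}

In nonlinear elasticity the unknown is a deformation $\phi$ with energy $\int_\Omega W(x,\n\phi)-f\cdot\phi$. The obstacle is a set $\{G<0\}$, and $\phi$ is admissible if $G(\phi)\ge0$ on $\Sigma$. We call a Lipschitz admissible $\phi$ an \emph{equilibrium near $x_0$} if it minimizes the energy among admissible maps which are close to $\phi$ in $W^{1,\infty}$ and agree with $\phi$ outside a small neighbourhood of $x_0$.

\begin{thrm}\label{main3}
Let $\Sigma$ be of class $C^{1,\alpha}$, $f\in L^\infty(\Omega)$, and $G\in C^2(\R^n)$ with $\n G\ne0$ on $\{G=0\}$. Let $x_0\in\Sigma$, let $W$ be $C^3$ near $(x_0,I)$, and suppose that $\C_0=D^2_MW(x_0,I)$ is an elasticity tensor of type (a), (b) or (c). There is $\ve>0$, depending only on $W$, $x_0$ and $\nu(x_0)$, with the following property. If $\phi$ is an equilibrium near $x_0$ with $G(\phi(x_0))=0$ and $|\n\phi-I|\le\ve$ a.e.\ near $x_0$, then $\phi$ is of class $C^{1,1/2}$ in a neighbourhood of $x_0$ in $\overline\Omega$. Moreover the conclusion of Theorem \ref{main2} holds for the gap $\mathfrak g=G\circ\phi$.
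\end{thrm}

\begin{rmrk}
The exponent $1/2$ cannot be improved, because of the solutions in Lemma \ref{profile}. The assumption $\alpha>1/2$ cannot be replaced by $\alpha<1/2$, since $u\cdot\nu=g$ on the contact set. We do not treat $\alpha=1/2$, nor materials in dimension $n\ge3$ which are far from types (a) and (b).
\end{rmrk}

Our starting point is the scheme used by Banerjee and Senapati \cite{BS} for the fractional parabolic Lam\'e operator. They construct the extension on the Fourier side and identify its Neumann datum. Following \cite{AITY,AM}, they adjoin $\Div u$ as a further unknown. They then modify the unknown by a factor depending on the extension variable, so that the boundary coupling disappears, and they conclude by scalar methods and a blowup. We use none of their theorems, but we follow these steps for the unilateral condition. For the isotropic system in a half-ball, the modified unknown is
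\begin{equation}\label{hintro}
h=u^n+\frac{\lambda+\mu}{2\mu}\,x_n\Div u+(\text{a smooth odd harmonic function}).
\end{equation}
It is harmonic, its trace is the normal displacement, and its normal derivative is a constant multiple of the contact pressure. So $h$ solves the scalar thin obstacle problem. That the flat isotropic problem is scalar goes back to the potentials of Boussinesq and Hertz, and it underlies \cite{Sch,RS2}.

For an anisotropic tensor there is in general no such $h$, and a small perturbation of the coefficients would normally cost a little in the exponent. We lose nothing for the following reason. By the Stroh formalism \cite{St,LB}, \emph{every} tensor has half-space solutions of homogeneity exactly $3/2$. We measure the distance of $u$ from the half-space solutions of its own frozen tensor, and we prove by compactness that this distance decays at a rate better than $3/2$. The reduction \eqref{hintro} is needed only for the reference tensor, to which the compactness arguments lead. The idea of linearizing the Lam\'e problem at a half-space solution is Andersson's \cite{An}. The alternative between fast decay and closeness to such a solution is modelled on the work of Figalli, Ros-Oton and Serra \cite{FRS} on nonlocal obstacle problems.

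We recall what else is known. For the scalar problem, optimal regularity is due to Athanasopoulos and Caffarelli \cite{AC}, and the regular free boundary was studied in \cite{ACS}. Variable coefficients were treated in \cite{Gu,GS,KRS,RS1}, the last paper reaching H\"older coefficients. For the system, Kinderlehrer \cite{Ki} obtained $H^2$ estimates, and Schumann \cite{Sch} proved for isotropic bodies that the gradient is H\"older continuous with some exponent. To our knowledge the sharp exponent has not been obtained for the system beyond the flat, homogeneous, isotropic case \cite{An,RS2}. For instance, in the recent work \cite{Inv} on an inverse obstacle problem, regularity at a curved elastic contact surface is taken as a hypothesis.

Section \ref{s:n} contains notation and the linear and scalar facts that we need. In Section \ref{s:ext} we construct the half-space solutions, and in Section \ref{s:red} we carry out the reduction. Section \ref{s:reg} formulates a local theorem and proves that the gradient is H\"older continuous. The blowup analysis occupies Section \ref{s:blow}, and the main results are proved in Section \ref{s:proof}.

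\section{Notations and Preliminaries}\label{s:n}

We write $x=(x',x_n)$ and identify $\R^{n-1}$ with $\{x_n=0\}$. For $x_0\in\R^{n-1}$ we set $B_r^+(x_0)=B_r(x_0)\cap\{x_n>0\}$ and $B_r'(x_0)=B_r(x_0)\cap\R^{n-1}$, and we omit $x_0$ when it is the origin. The letter $\xi$ denotes a unit vector of $\R^{n-1}$. Maps take values in $\R^N$, where $N=n$ except in the scalar case and in Remark \ref{two}. The last coordinate vectors of $\R^n$ and $\R^N$ are $e_n$ and $e_N$. We denote by $\T_r$ the maps in $H^1(B_r^+)$ which vanish on the spherical part of the boundary. We put
\[
\ip FG_r=\frac1{|B_r^+|}\int_{B_r^+}F:G,\qquad [F]_r=\ip FF_r^{1/2},
\]
\[
\|v\|_r=[\n v]_r+r^{-1}[v]_r,\qquad \Phi_v(r)=[\n v-(\n v)_r]_r,
\]
where $(\cdot)_r$ is the mean value. For other centres we write $\|v\|_{x_0,r}$ and $\Phi_v(x_0,r)$, and we use the same symbols for full balls in $\{x_n>0\}$. By summing over dyadic radii and using Poincar\'e's inequality, one obtains for $\beta>0$ the standard fact
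\begin{equation}\label{taylor}
\Phi_v(r)\le\omega r^\beta\ \text{ for all } r\le1\quad\Longrightarrow\quad \|v-\ell\|_r\le C\omega r^\beta\ \text{ for all } r\le1,
\end{equation}
for some affine map $\ell$.

A \emph{tensor} is a constant symmetric linear map $A$ of $\R^{N\times n}$ such that, for some $c>0$,
\begin{equation}\label{coer}
\int_{\R^n_+}A\n\vf:\n\vf\ge c\int_{\R^n_+}|\n\vf|^2\qquad\text{for all }\vf\in H^1(\R^n_+;\R^N).
\end{equation}
This is an open condition on symmetric maps. Elasticity tensors satisfy it by Korn's inequality. It implies the Legendre--Hadamard condition, so the matrix $T$ defined by $Tz=(A(z\otimes e_n))e_n$ is positive definite. The \emph{traction} of $u$ is $(A\n u)e_n$. For a smooth solution of $\Div A\n u=0$ and $\vf\in\T_r$ we have $\int_{B_r^+}A\n u:\n\vf=-\int_{B_r'}(A\n u)e_n\cdot\vf$.

\begin{definition}\label{etasol}
Let $F$ be a constant matrix and $\eta\ge0$. A map $u\in H^1(B_r^+)$ is an \emph{$\eta$-solution for $(A,F)$ in $B_r^+$} if $u^N\ge0$ on $B_r'$ and
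\[
\ip{A\n u+F}{\n\vf}_r\ge-\eta[\n\vf]_r\qquad\text{for all $\vf\in\T_r$ with $u^N+\vf^N\ge0$ on $B_r'$.}
\]
We omit $F$ when $F=0$, and we say \emph{solution} when $\eta=0$. A map $u$ is \emph{shear-free} if $\ip{A\n u}{\n\vf}_r=0$ for all $\vf\in\T_r$ with $\vf^N=0$ on $B_r'$.
\end{definition}

Solutions for $A$ are shear-free. One can always achieve $F=0$ by adding $x_nT^{-1}Fe_n$ to $u$, which changes neither the trace nor $\Phi_u$. We denote by $\Lc_A$ the space of affine maps $\ell$ with $\ell^N=0$ on $\R^{n-1}$ and $(A\n\ell)e_n=0$. Such a map is determined by the traces of its first $N-1$ components, which are arbitrary affine functions. Thus $\Lc_A$ depends continuously on $A$.

We shall meet three linear problems. The \emph{interior problem} is posed in a ball, with test functions in $H_0^1$. The \emph{free problem} is posed in a half-ball, with test functions in $\T_r$. The \emph{slip problem} is posed in a half-ball, and both $v$ and the test functions $\vf\in\T_r$ have vanishing last component on $B_r'$.

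\begin{lemma}\label{lin}
In each of the three problems the following holds, for any constant matrix $F$.
\begin{itemize}
\item[(i)] If $\ip{A\n v+F}{\n\vf}_R=0$ for all test functions, then $|D^2v|\le CR^{-1}\Phi_v(R)$ in the concentric (half-)ball of radius $R/2$.
\item[(ii)] If $0<\beta<1$ and $|\ip{A\n v+F}{\n\vf}_r|\le\omega r^\beta[\n\vf]_r$ for all $r\le R$ and all test functions at radius $r$, then $\Phi_v(r)\le C(r/R)^\beta\Phi_v(R)+C\omega r^\beta$ for $r\le R$.
\end{itemize}
The constants depend only on $n$, $N$, $\beta$, $|A|$ and $c$ in \eqref{coer}.
\end{lemma}

This is classical linear theory; see \cite[Chapter III]{Gia} for the method. For (i) one subtracts an affine map, applies Caccioppoli's inequality to tangential difference quotients, and recovers the normal derivatives from the system. Part (ii) follows by comparison and Campanato's iteration lemma.

A \emph{scalar solution} is a solution in the sense of Definition \ref{etasol} with $N=1$ and $A$ the identity. We use the following results from \cite{AC,ACS}; see also \cite[Chapter 9]{PSU}.

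\begin{thrm}\label{scalar}
A scalar solution in $B_1^+$ satisfies $\|h\|_{C^{1,1/2}(\overline{B_{3/4}^+})}\le C\|h\|_1$. If $h\not\equiv0$, its frequency $r\int_{B_r^+}|\n h|^2\big/\int_{\p B_r\cap\R^n_+}h^2$ is nondecreasing in $r$, and it is constant only if $h$ is homogeneous. The nonzero homogeneous scalar solutions with degree in $(1,2)$ are the functions $t\re(x\cdot\xi+ix_n)^{3/2}$, $t>0$.
\end{thrm}

\begin{lemma}\label{cons}
\begin{itemize}
\item[(i)] If $h$ is a scalar solution in $B_1^+$ and $L$ is any affine function, then $|\n h(x)-\n h(0)|\le C|x|^{1/2}\|h-L\|_1$ in $B_{1/4}^+$.
\item[(ii)] Let $h$ be a scalar solution in every half-ball. If $\|h\|_r=O(r^{2/5})$ as $r\to0$ and $\|h\|_r=O(r^{3/4})$ as $r\to\infty$, then $h=t\re(x\cdot\xi+ix_n)^{3/2}$ for some $t\ge0$ and some $\xi$.
\item[(iii)] Let $h\in H^1(B_1^+)$ vanish on $B_1'\cap\{x\cdot\xi<0\}$, and let $\ip{\n h}{\n\vf}_1=0$ for all $\vf\in\T_1$ which vanish there. Then $h=h_1+h_2$, where $\|h_2\|_r\le Cr^{3/2}\|h\|_1$ for $r\le1$ and
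\[
h_1=c_0\re(x\cdot\xi+ix_n)^{3/2}+(c_1+c_2\cdot x')\re(x\cdot\xi+ix_n)^{1/2},
\]
with $c_2\perp\xi$ and $|c_0|+|c_1|+|c_2|\le C\|h\|_1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $B_{1/2}'$ contains no point of the boundary of $\{h>0\}$, then $h$ solves the free or the slip problem in $B_{1/2}^+$, and Lemma \ref{lin}(i) applies. Otherwise $h(y)=0$ and $\n h(y)=0$ at some $y\in B_{1/2}'$. Then $\|h\|_{y,r}\le Cr^{1/2}\|h\|_1$ for $r\le1/4$. Since $\|L\|_1\le C\|L\|_{y,r}$, we get
\[
\|h\|_1\le\|h-L\|_1+C\|L\|_{y,r}\le C_r\|h-L\|_1+Cr^{1/2}\|h\|_1 .
\]
For $r$ small this gives $\|h\|_1\le C\|h-L\|_1$, and Theorem \ref{scalar} concludes.

(ii) Let $h\not\equiv0$. The limits of the frequency at $0$ and at $\infty$ are degrees of homogeneous solutions, namely of blowups and blowdowns of $h$. The growth assumptions place both in $[7/5,7/4]$. So both equal $3/2$, and $h$ is homogeneous.

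(iii) Expanding in eigenfunctions of the mixed problem on the half-sphere, we write $h$ as an orthogonal sum of homogeneous solutions of positive degree. By difference quotients, the derivative of such a solution in a direction of the edge $\{x\cdot\xi=x_n=0\}$ is again a homogeneous $H^1_{loc}$ solution. Hence each homogeneous solution is a polynomial in the edge variables. Its top coefficients solve the plane problem, so they are multiples of $\re(x\cdot\xi+ix_n)^{j+1/2}$ for an integer $j\ge0$. The degrees are therefore $1/2,3/2,5/2,\dots$, and the first two give the terms in $h_1$. The bounds follow from orthogonality.
\end{proof}

\section{The extension problem and the half-space solutions}\label{s:ext}

Let $A$ be a tensor and fix $\xi$. Define $N\times N$ matrices by $Qz=(A(z\otimes\xi))\xi$ and $Rz=(A(z\otimes\xi))e_n$. For a map which depends only on $s=x\cdot\xi$ and $x_n$, the symmetry of $A$ gives
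\begin{equation}\label{plane}
\Div A\n u=Q\p_s^2u+(R+R^T)\p_s\p_nu+T\p_n^2u,\qquad (A\n u)e_n=R\p_su+T\p_nu .
\end{equation}
We first extend boundary data with a single frequency. The next lemma is a standard part of the Stroh formalism \cite{St,LB}.

\begin{lemma}\label{stroh}
There is a complex matrix $J$, depending smoothly on $(A,\xi)$ and with spectrum in the open upper half-plane, such that $Q+(R+R^T)J+TJ^2=0$. The matrix $Z=-i(R+TJ)$ is Hermitian and positive definite.
\end{lemma}

\begin{proof}
The map $e^{is}v(x_n)$ solves the system if and only if $Tv''+i(R+R^T)v'-Qv=0$. The polynomial $\det(Q+\zeta(R+R^T)+\zeta^2T)$ is real, and it has no real roots by the Legendre--Hadamard condition. So the solutions $v$ which decay as $x_n\to\infty$ form a space of dimension $N$, which depends smoothly on $(A,\xi)$. For such $v$, integration by parts gives
\[
\int_0^\infty A(iv\otimes\xi+v'\otimes e_n):\overline{(iv\otimes\xi+v'\otimes e_n)}\,dx_n=-\big(iRv(0)+Tv'(0)\big)\cdot\overline{v(0)} .
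\]
The left side is real. It is at least $c\int_0^\infty(|v|^2+|v'|^2)$, as one sees by applying \eqref{coer} to $e^{is}v(x_n)\chi(x'/k)$, with a cutoff $\chi$, and letting $k\to\infty$. Hence $v$ is determined by $v(0)$. By translation invariance $v=e^{ix_nJ}v(0)$ for some matrix $J$, which has the stated properties. The right side equals $Zv(0)\cdot\overline{v(0)}$, which proves the claim on $Z$.
\end{proof}

We define
\begin{equation}\label{mdef}
m(A,\xi)=(Z^{-1}e_N\cdot e_N)^{-1}>0,\qquad \mathbf a=m(A,\xi)Z^{-1}e_N ,
\end{equation}
so that $\mathbf a^N=1$ and $Z\mathbf a=m(A,\xi)e_N$. For $\varrho>0$, the map $e^{i\varrho s}e^{i\varrho x_nJ}\mathbf a$ solves the system. Its last component has trace $e^{i\varrho s}$, and its traction is $-\varrho\,m(A,\xi)e^{i\varrho s}e_N$. Thus $\varrho\,m(A,\xi)$ is the symbol of the operator which sends the normal displacement to the pressure.

For $b\in\R$ we now set
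\begin{equation}\label{Pdef}
P^A_{\xi,b}(x)=\re\Big[\big((x\cdot\xi-b)I+x_nJ\big)^{3/2}\mathbf a\Big],\qquad P^A_\xi=P^A_{\xi,0},
\end{equation}
where $z^{3/2}$ is the branch which is positive for $z>0$ and is cut along the negative imaginary axis.

\begin{lemma}\label{profile}
For $t\ge0$ and $\ell\in\Lc_A$, the map $tP^A_{\xi,b}+\ell$ is a solution for $A$ in every half-ball. On $\R^{n-1}$,
\begin{equation}\label{Ptrace}
(P^A_{\xi,b})^N=(x\cdot\xi-b)_+^{3/2},\qquad (A\n P^A_{\xi,b})e_n=-\tfrac32m(A,\xi)\,(x\cdot\xi-b)_-^{1/2}\,e_N .
\end{equation}
The map $(A,\xi,b)\mapsto P^A_{\xi,b}\in H^1(B_1^+)$ is of class $C^1$.
\end{lemma}

\begin{proof}
The system holds by \eqref{plane} and the equation for $J$. On the boundary, with $s=x\cdot\xi-b$, the last component is $\re(s+i0)^{3/2}=s_+^{3/2}$. The traction is $\frac32\re[(s+i0)^{1/2}\,iZ\mathbf a]=-\frac32m\,s_-^{1/2}e_N$. This proves \eqref{Ptrace}, and the variational inequality follows. As a function of $(s,x_n)$, the map \eqref{Pdef} is homogeneous of degree $3/2$. It is smooth away from the origin, jointly with $(A,\xi)$. Its second derivatives are therefore $O((|s|+x_n)^{-1/2})$, which is locally in $L^3$. This gives the last assertion.
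\end{proof}

For $\dot t,\dot b\in\R$ and $\dot\xi\in\R^{n-1}$ with $\dot\xi\perp\xi$, let $V$ be the derivative of $tP^A_{\xi,b}$ at $(t,\xi,b)=(1,\xi,0)$ in the direction $(\dot t,\dot\xi,\dot b)$. Then $V\in H^1(B_1^+)$ is shear-free, it has zero traction on $\{x\cdot\xi>0\}$, and
\begin{equation}\label{Vtrace}
V^N=\dot t\,(x\cdot\xi)_+^{3/2}+\tfrac32(x\cdot\dot\xi-\dot b)(x\cdot\xi)_+^{1/2}\qquad\text{on }\R^{n-1}.
\end{equation}
These are exactly the traces of the functions $h_1$ in Lemma \ref{cons}(iii).

\section{Reduction to a scalar problem}\label{s:red}

\begin{definition}\label{reddef}
A tensor $A$ is \emph{reducible} if there are $m>0$, $\rho\in(0,1)$ and $C$ such that for every shear-free $u$ in $B_1^+$ there is a function $h$ with
\[
h=u^N\ \text{ on }B_\rho',\qquad \ip{A\n u}{\n\vf}_\rho=m\ip{\n h}{\n\vf^N}_\rho\ \text{ for }\vf\in\T_\rho,\qquad \|h\|_\rho\le C\|u\|_1 .
\]
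We call $h$ the \emph{companion} of $u$.
\end{definition}

The companion is harmonic and its Cauchy data on $B_\rho'$ are prescribed, so it is unique. If $u$ is a solution for $A$, then $h$ is a scalar solution, as one sees by taking $\vf$ parallel to $e_N$.

\begin{lemma}\label{rediso}
The isotropic tensor \eqref{iso} is reducible, with $m=2\mu(\lambda+\mu)/(\lambda+2\mu)$.
\end{lemma}

\begin{proof}
Suppose first that $u$ is smooth up to $B_1'$. Put $\kappa=(\lambda+\mu)/\mu>0$ and adjoin the unknown $\vartheta=\Div u$. Then
\[
\Delta u+\kappa\n\vartheta=0,\quad \Delta\vartheta=0\ \text{ in }B_1^+,\qquad \p_nu^j+\p_ju^n=0\ \text{ on }B_1'\quad(j<n).
\]
It follows that $h_0=u^n+\frac\kappa2x_n\vartheta$ is harmonic. Let $\Delta'$ be the Laplacian in $x'$. On $B_1'$, the boundary condition and the last equation of the system give
\[
\p_n\vartheta=\p_n^2u^n-\Delta'u^n,\qquad \p_n^2u^n=-\Delta'u^n-\kappa\p_n\vartheta .
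\]
Hence $(1+\kappa)\p_n\vartheta=-2\Delta'h_0=2\p_n^2h_0$ there. In other words, the harmonic function
\[
q=(1+\kappa)\vartheta-2\p_nh_0
\]
has zero Neumann datum, and it extends evenly to a harmonic function in $B_1$. Therefore
\[
h=h_0-\frac1{2\kappa}\int_0^{x_n}q(x',\tau)\,d\tau
\]
is harmonic and equals $u^n$ on $B_1'$. On $B_1'$ we have $\p_nu^n=\p_nh_0-\frac\kappa2\vartheta$, so the normal traction is
\[
2\mu\p_nu^n+\lambda\vartheta=2\mu\p_nh_0-\mu\vartheta=\frac{2\mu\kappa}{1+\kappa}\Big(\p_nh_0-\frac q{2\kappa}\Big)=m\,\p_nh .
\]
This gives the first two requirements. Caccioppoli's inequality for $\vartheta$, with $x_n$ included in the cutoff, yields $[x_n\n\vartheta]_{3/4}\le C\|u\|_1$. Thus $\|h_0\|_{3/4}+[q]_{3/4}\le C\|u\|_1$. Interior estimates for the even extension of $q$ now give $\|h\|_{1/2}\le C\|u\|_1$.

For general $u$ we mollify in $x'$. The mollified maps are shear-free in a slightly smaller half-ball, and they are smooth up to the boundary because the system determines their normal derivatives. The construction is linear and bounded, so we may pass to the limit.
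\end{proof}

The extension of Section \ref{s:ext} shows that the same reduction is possible whenever the symbol is radial.

\begin{lemma}\label{redrad}
If $m(A,\xi)=m$ does not depend on $\xi$, then $A$ is reducible. In particular, elasticity tensors of types (b) and (c) with $\nu(x_0)=-e_n$ are reducible.
\end{lemma}

\begin{proof}
Let $u$ be shear-free and let $\psi=\chi u^N|_{B_1'}\in H^{1/2}(\R^{n-1})$, where $\chi\in C_0^\infty(B_1)$ equals $1$ on $B_{3/4}$. Let $\tilde h$ be the harmonic extension of $\psi$. Let $\tilde u$ be the real part of the map whose Fourier transform in $x'$, at the frequency $\varrho\xi$, is $\hat\psi(\varrho\xi)e^{i\varrho x_nJ}\mathbf a$. By Plancherel's theorem $\|\tilde u\|_1+\|\tilde h\|_1\le C\|u\|_1$. By the discussion after \eqref{mdef}, $\tilde u$ solves the system, $\tilde u^N=\psi$ on the boundary, and the traction of $\tilde u$ is $m\,\p_n\tilde h\,e_N$.

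The difference $z=u-\tilde u$ solves the slip problem in $B_{3/4}^+$, and so do its tangential derivatives. Applying Caccioppoli's inequality on $j$ nested half-balls, and then Lemma \ref{lin}(i), we find that the normal traction $\tau$ of $z$ satisfies $|D_{x'}^j\tau|\le C^{j+1}j!\,\|u\|_1$ on $B_{1/4}'$. So the series
\[
k=\frac1m\sum_{j\ge0}\frac{(-1)^jx_n^{2j+1}}{(2j+1)!}(\Delta')^j\tau
\]
converges in a fixed ball. Its sum is harmonic, with $k=0$ and $m\p_nk=\tau$ on the boundary. Thus $h=\tilde h+k$ is a companion of $u$.

In case (b) the symbol is radial by rotation invariance. In case (c) we have $\xi=\pm1$, and complex conjugation shows that $Z(-\xi)=\overline{Z(\xi)}$.
\end{proof}

\section{Regularity theory for the flattened problem}\label{rl}\label{s:reg}

From now on $A_0$ is a fixed reducible tensor, and all constants may depend on it. Let $\mathcal D_1\subset\R^N$ and $\mathcal D_2\subset\R^{N\times n}$ be closed convex sets. Let $S(x,z,M)\in\R^{N\times n}$ be defined on $\overline{B_1^+}\times\mathcal D_1\times\mathcal D_2$ and be $C^1$ in $M$, with $D_MS$ symmetric. We assume
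\begin{align}
&|D_MS-A_0|\le\ve_0,\qquad |D_MS(x,z,M)-D_MS(x,z,\tilde M)|\le K|M-\tilde M|,\label{H1}\\
&|S(x,z,M)-S(\tilde x,\tilde z,M)|\le K(1+|z|+|M|)|x-\tilde x|^\alpha+K|z-\tilde z|.\label{H2}
\end{align}
We consider $u\in H^1(B_1^+)$, with $(u,\n u)\in\mathcal D_1\times\mathcal D_2$ a.e.\ and $u^N\ge0$ on $B_1'$, such that
\begin{equation}\label{VI}
\int_{B_1^+}S(x,u,\n u):\n\vf+f\cdot\vf\ge0\qquad\text{for all $\vf\in\T_1$ with $u^N+\vf^N\ge0$ on $B_1'$,}
\end{equation}
where $|f|\le K(1+|u|+|\n u|)$. We denote by $\Gamma$ the boundary of $\{u^N>0\}$ relative to $B_1'$. The main results will follow from the next theorem, which is proved in Section \ref{s:proof}.

\begin{thrm}\label{local}
There is $\ve_0>0$, depending only on $A_0$, such that under \eqref{H1}--\eqref{VI} we have $u\in C^{1,1/2}(\overline{B_{1/2}^+})$, with a bound depending only on $A_0$, $\alpha$, $K$ and $\|u\|_1$. Moreover the conclusion of Theorem \ref{main2} holds in $B_{1/2}'$ for the gap $u^N$.
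\end{thrm}

We begin with a decay estimate for the model problem.

\begin{lemma}\label{model}
If $v$ is a solution for $(A_0,F)$ in $B_1^+$, then $\Phi_v(r)\le Cr^{1/2}\Phi_v(1)$ for $r\le1$.
\end{lemma}

\begin{proof}
We may assume $F=0$ and $\Phi_v(1)=1$. Choose an affine $L$ with $\|v-L\|_1\le C$. Since $v$ is shear-free, testing with a cutoff times a constant vector shows that the first $N-1$ components of $(A_0\n L)e_n$ are bounded by $C$. After adding to $L$ a map $x_nz$ with $|z|\le C$, we may assume that $L$ is shear-free.

The companion of $L$ is the affine function $L_0=L^N(x',0)+m^{-1}x_n(A_0\n L)e_n\cdot e_N$. Let $k$ be the companion of $v-L$, so that $\|k\|_\rho\le C$. Then $k+L_0$ is the companion of $v$, hence a scalar solution. Lemma \ref{cons}(i) gives $|\n k(x)-\n k(0)|\le C|x|^{1/2}$ in $B_{\rho/4}^+$.

The map $w=v-L-ke_N$ has $w^N=0$ on $B_\rho'$. With $F'=A_0(e_N\otimes\n k(0))$, it satisfies $|\ip{A_0\n w+F'}{\n\vf}_r|\le Cr^{1/2}[\n\vf]_r$ for $r\le\rho/4$ and all test functions of the slip problem. Lemma \ref{lin}(ii) yields $\Phi_w(r)\le Cr^{1/2}$, and the claim follows.
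\end{proof}

\begin{lemma}\label{step}
There are $\theta_0\in(0,1/2)$ and $\ve_1>0$ such that if $u$ is an $\eta$-solution for $(A_0,F)$ in $B_r^+$ with $\eta\le\ve_1\Phi_u(r)+\eta'$, then
\[
\Phi_u(\theta_0r)\le\theta_0^{2/5}\Phi_u(r)+C\eta' .
\]
The same holds in full balls, where there is no constraint.
\end{lemma}

\begin{proof}
By \eqref{coer} there is a solution $v$ for $(A_0,F)$ with $v-u\in\T_r$. Testing the two inequalities with $v-u$ and $u-v$ and adding, we get $[\n(u-v)]_r\le C\eta$. By Lemma \ref{model}, or by Lemma \ref{lin}(i) in a full ball,
\[
\Phi_u(\theta_0r)\le C\theta_0^{1/2}\Phi_u(r)+C\theta_0^{-n/2}\eta .
\]
We choose first $\theta_0$ and then $\ve_1$.
\end{proof}

We also take $\ve_1\le c/2$, where $c$ is the constant of $A_0$ in \eqref{coer}. Then all symmetric $A$ with $|A-A_0|\le\ve_1$ are tensors, with uniform constants.

\begin{prop}\label{holder}
If $\ve_0\le\ve_1$, then $u$ in \eqref{VI} belongs to $C^{1,2/5}(\overline{B_R^+})$ for every $R<1$.
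\end{prop}

\begin{proof}
Consider concentric half-balls, or full balls, contained in $B_1^+$ and with centre $x_0$. Let $z_r,M_r$ be the means of $u,\n u$, and put $\Psi(r)=1+[u]_r+[\n u]_r$. By \eqref{H1}, \eqref{H2} and Poincar\'e's inequality,
\[
\big[S(x,u,\n u)-S(x_0,z_r,M_r)-A_0(\n u-M_r)\big]_r\le\ve_0\Phi_u(r)+Cr^\alpha\Psi(r).
\]
The term with $f$ contributes at most $Cr\Psi(r)[\n\vf]_r$. Lemma \ref{step} gives the first of the inequalities
\[
\Phi_u(\theta_0r)\le\theta_0^{2/5}\Phi_u(r)+Cr^\alpha\Psi(r),\qquad \Psi(\theta_0r)\le(1+Cr)\Psi(r)+C\Phi_u(r),
\]
and the second follows by comparing $u$ and $\n u$ with their means. For a large constant $\Lambda$, the quantity $Y=\Psi+\Lambda\Phi_u$ therefore satisfies $Y(\theta_0r)\le(1+Cr^\alpha)Y(r)$. Since $\alpha>2/5$, iteration from a radius $r_0$ gives, for $r\le r_0$,
\[
\Psi(r)\le C\Psi(r_0),\qquad \Phi_u(r)\le C(r/r_0)^{2/5}\Phi_u(r_0)+Cr^{2/5}\Psi(r_0).
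\]
We apply this with a fixed $r_0$ to boundary centres and to centres far from the boundary. For a centre at small height $d$ we apply it with $r_0=d$. In that case $\Psi(d)\le C$ and $\Phi_u(d)\le Cd^{2/5}$, because $B_d(x_0)\subset B_{2d}^+(x_0')$. Campanato's criterion concludes the proof.
\end{proof}

\section{Blowup analysis at the free boundary}\label{s:blow}

We write $u\in\Sc(A,\omega,R)$ if $u$ is an $\omega r^\gamma$-solution for $A$ in $B_r^+$ for every $r\le R$, and $\|u\|_r\to0$ as $r\to0$. This class scales as follows:
\begin{equation}\label{scale}
v(x)=\frac{u(r_0x)}{\Lambda r_0}\quad\Longrightarrow\quad v\in\Sc\Big(A,\frac{\omega r_0^\gamma}\Lambda,\frac R{r_0}\Big),\qquad \|v\|_r=\frac{\|u\|_{r_0r}}\Lambda .
\end{equation}
In this section $|A-A_0|\le\ve_1$. Up to and including Lemma \ref{flat}, the constants do not depend on $\gamma\in(1/2,3/4]$.

A map $u\in\Sc(A,\omega,1)$ is an $(\omega r^\gamma+\ve_1\Phi_u(r))$-solution for $(A_0,(A-A_0)(\n u)_r)$ in $B_r^+$. We iterate Lemma \ref{step} and use \eqref{taylor}, in which $\ell=0$ because $\|u\|_r\to0$. This gives
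\begin{equation}\label{van}
\|u\|_r\le Cr^{2/5}\big(\Phi_u(1)+\omega\big),\qquad r\le1 .
\end{equation}

Our first lemma identifies the blowup limits.

\begin{lemma}\label{compact}
Let $A_k\to A_0$ and $\eta_k\to0$, and let $u_k$ be an $\eta_k$-solution for $A_k$ in $B_1^+$. Let either
\begin{itemize}
\item[(i)] $U_k=0$, or
\item[(ii)] $U_k=t_kP^{A_k}_{\xi_k,b_k}+\ell_k$, with $t_k\to\infty$, $\xi_k\to\xi$, $b_k\to0$ and $\ell_k\in\Lc_{A_k}$.
\end{itemize}
Suppose that $w_k=u_k-U_k$ converges weakly in $H^1(B_1^+)$ to $w$. Then for every $r<1$ the convergence is strong in $H^1(B_r^+)$. In case (i), $w$ is a solution for $A_0$ in $B_r^+$. In case (ii),
\begin{equation}\label{mixed}
w^N=0\ \text{ on }B_r'\cap\{x\cdot\xi<0\},\qquad \ip{A_0\n w}{\n\vf}_r=0
\end{equation}
for all $\vf\in\T_r$ whose last component vanishes on that set.
\end{lemma}

\begin{proof}
Let $p_k\ge0$ be the pressure of $U_k$, so that its traction is $-p_ke_N$. Where $p_k>0$ we have $U_k^N=0$, and hence $w_k^N=u_k^N\ge0$. Let $\mathcal K$ be the set of $\psi\in H^1(B_1^+)$ with $\psi^N\ge0$ on $B_1'$ in case (i), and with $\psi^N=0$ on $B_1'\cap\{x\cdot\xi<0\}$ in case (ii).

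Call $\psi\in\mathcal K$ \emph{good} if, for all large $k$, we have $U_k^N+\psi^N\ge0$ and $p_k\psi^N=0$ on $B_1'$. In case (i) every $\psi\in\mathcal K$ is good. In case (ii), $\psi$ is good if $\psi^N$ is bounded and vanishes on $B_1'\cap\{x\cdot\xi<\delta\}$ for some $\delta>0$. By translating, cutting off and truncating, such maps approximate any element of $\mathcal K$ in $H^1(B_r^+)$, $r<1$.

Let $\psi$ be good and $\chi\in C_0^\infty(B_1)$, $0\le\chi\le1$. The variation $\vf=\chi^2(\psi-w_k)$ is allowed, since $u_k+\vf=(1-\chi^2)u_k+\chi^2(U_k+\psi)$. We also have $\int A_k\n U_k:\n\vf=-\int_{B_1'}p_k\chi^2w_k^N$. Therefore
\begin{equation}\label{mosco}
\int_{B_1^+}A_k\n w_k:\n\big(\chi^2(\psi-w_k)\big)\ge\int_{B_1'}p_k\chi^2w_k^N-o(1)\ge-o(1).
\end{equation}
In case (i) it is clear that $w\in\mathcal K$. In case (ii) we take $\psi=0$ and see that the nonnegative functions $p_k\chi^2w_k^N$ have bounded integrals. As $p_k\to\infty$ locally uniformly in $\{x\cdot\xi<0\}$, we again get $w\in\mathcal K$.

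Put $z_k=w_k-w$, which tends to $0$ weakly in $H^1$ and strongly in $L^2$. The left side of \eqref{mosco} equals
\[
\int A_0\n w:\n\big(\chi^2(\psi-w)\big)-\int A_k\n(\chi z_k):\n(\chi z_k)+o(1).
\]
By \eqref{coer} we obtain
\[
c\limsup_{k\to\infty}\int|\n(\chi z_k)|^2\le\int A_0\n w:\n\big(\chi^2(\psi-w)\big)
\]
for all good $\psi$, and then by approximation for all $\psi\in\mathcal K$. The choice $\psi=w$ gives strong convergence. The choice $\psi=w+\vf$, with $\chi=1$ on $B_r$, gives the limit problem.
\end{proof}

The next lemma says that $u$ is close to a half-space solution at any scale where it stops decaying quickly.

\begin{lemma}\label{dich}
For every $\sigma>0$ there are $\delta_1>0$ and $R>1$ with the following property. Suppose that $|A-A_0|\le\delta_1$, $u\in\Sc(A,\delta_1,R)$, $\|u\|_1=1$, and $\|u\|_r\le r^{3/4}$ for $1\le r\le R$. Then $\|u-tP^A_\xi\|_1\le\sigma$ for some $t\ge0$ and some $\xi$.
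\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(A_k,u_k)$ with $\delta_1=1/k$ and $R=k$. By Lemma \ref{compact}(i), applied at every scale, a subsequence converges strongly in $H^1$ on every half-ball to a solution $w$ for $A_0$. We have $\|w\|_r\le r^{3/4}$ for $r\ge1$ and, by \eqref{van}, $\|w\|_r\le Cr^{2/5}$ for $r\le1$.

The companions of $w$ at different scales agree, by uniqueness. They define a scalar solution $h$ in the half-space with $\|h\|_{\rho r}\le C\|w\|_r$ for all $r$. By Lemma \ref{cons}(ii), $h=t\re(x\cdot\xi+ix_n)^{3/2}$. So $w$ and $tP^{A_0}_\xi$ are shear-free, and their last components have the same trace. Their difference solves the slip problem in the half-space. By Lemma \ref{lin}(i), its second derivatives are $O(r^{-1/4})$ in $B_r^+$ as $r\to\infty$, so it is affine. It vanishes because its norm $\|\cdot\|_r$ tends to $0$ with $r$. Thus $\|u_k-tP^{A_k}_\xi\|_1\to0$, a contradiction.
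\end{proof}

We now show that closeness to a half-space solution improves at smaller scales.

\begin{lemma}\label{flat}
There are $\theta\in(0,1/2)$, $\delta>0$ and $C_1$ with the following property. Let $\ve>0$, $|A-A_0|\le\delta$ and $u\in\Sc(A,\delta\ve,1)$. Suppose that
\[
\|u-tP^A_{\xi,b}-\ell\|_1\le\ve\le\delta t,\qquad |b|\le\tfrac12,\quad \ell\in\Lc_A .
\]
Then there are $t',\xi',b'$ and $\ell'\in\Lc_A$ such that $|b'|\le\theta/2$,
\begin{gather}
|t'-t|+t|\xi'-\xi|+t|b'-b|+\|\ell'-\ell\|_1\le C_1\ve,\label{incr}\\
\|u-t'P^A_{\xi',b'}-\ell'\|_\theta\le\theta^{3/4}\ve.\label{impr}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: the linear problem.} Let $w$ satisfy \eqref{mixed} with $r=1/2$, and let $\|w\|_1\le1$. We claim that there are $V$ as in \eqref{Vtrace}, for the tensor $A_0$, and $\ell_*\in\Lc_{A_0}$ such that
\begin{equation}\label{linexp}
|\dot t|+|\dot\xi|+|\dot b|+\|\ell_*\|_1\le C_*,\qquad \|w-V-\ell_*\|_r\le C_*r^{7/8}\quad(r\le1),
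\end{equation}
with $C_*$ depending only on $A_0$.

Indeed, $w$ is shear-free in $B_{1/2}^+$, and its companion satisfies the hypotheses of Lemma \ref{cons}(iii) in $B_{\rho/2}^+$. Write the companion as $h_1+h_2$, and choose $V$ so that $V^N=h_1$ on the boundary. The map $z=w-V-h_2e_N$ has $z^N=0$ on $B_{\rho/2}'$. For $r\le\rho/2$ it satisfies $|\ip{A_0\n z}{\n\vf}_r|\le Cr^{3/2}[\n\vf]_r$ for all test functions of the slip problem. By Lemma \ref{lin}(ii) and \eqref{taylor}, there is an affine $\ell_*$ with $\|z-\ell_*\|_r\le Cr^{7/8}$. This gives \eqref{linexp}.

It remains to see that $\ell_*\in\Lc_{A_0}$. The rescalings $r^{-1}(w-V)(rx)$ and $r^{-1}z(rx)$ differ from $r^{-1}\ell_*(rx)$ by $o(1)$ in $H^1(B_1^+)$. Since $z^N$ has zero trace, so does $\ell_*^N$. Since $w-V$ has zero traction on $\{x\cdot\xi>0\}$, we get $(A_0\n\ell_*)e_n=0$.

We now fix $\theta$ with $C_*\theta^{7/8}\le\frac12\theta^{3/4}$, and we set $C_1=C_*+1$.

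\emph{Step 2: compactness.} Suppose that no $\delta$ works. Normalizing $\ve=1$, we find counterexamples with $A_k\to A_0$, $u_k\in\Sc(A_k,1/k,1)$ and $t_k\ge k$. We may assume $\xi_k\to\xi$ and $b_k\to b$. Since $\Phi_{u_k}(1)\le Ct_k$, estimate \eqref{van} gives $\|u_k/t_k\|_r\le Cr^{2/5}$. In particular $\ell_k/t_k$ is bounded. Along a subsequence, $u_k/t_k$ converges in $H^1(B_1^+)$ to $P^{A_0}_{\xi,b}+\ell$ with $\ell\in\Lc_{A_0}$. This limit vanishes at the origin together with its gradient. So both its gap and its pressure vanish there, and \eqref{Ptrace} forces $b=0$.

Lemma \ref{compact}(ii) now applies. Along a subsequence, $w_k=u_k-t_kP^{A_k}_{\xi_k,b_k}-\ell_k$ converges strongly in $H^1(B_{1/2}^+)$ to a map $w$ as in Step 1.

\emph{Step 3: the new parameters.} With $\dot t,\dot\xi,\dot b,\ell_*$ from \eqref{linexp}, set
\[
t_k'=t_k+\dot t,\qquad \xi_k'=\frac{\xi_k+\dot\xi/t_k}{|\xi_k+\dot\xi/t_k|},\qquad b_k'=b_k+\frac{\dot b}{t_k},\qquad \ell_k'=\ell_k+\ell_{*,k},
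\]
where $\ell_{*,k}\in\Lc_{A_k}$ tends to $\ell_*$. Then $b_k'\to0$ and $t_k(\xi_k'-\xi_k)\to\dot\xi$. By the $C^1$ dependence in Lemma \ref{profile},
\[
t_k'P^{A_k}_{\xi_k',b_k'}-t_kP^{A_k}_{\xi_k,b_k}\to V\qquad\text{in }H^1(B_1^+).
\]
So the left side of \eqref{impr} tends to $\|w-V-\ell_*\|_\theta\le\frac12\theta^{3/4}$. All the conclusions hold for large $k$, which is a contradiction.
\end{proof}

The two lemmas combine to give a uniform expansion.

\begin{prop}\label{expansion}
There is $\ve_2>0$, depending only on $A_0$, with the following property. If $|A-A_0|\le\ve_2$, $u\in\Sc(A,1,1)$ and $\|u\|_1\le1$, then there are $t\in[0,C]$ and $\xi$ such that
\[
\|u-tP^A_\xi\|_r\le Cr^\gamma\qquad\text{for all }r\le1 .
\]
Here $C$ depends only on $A_0$ and $\gamma$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of constants.} There are $0<c_0<C_0$ such that $\|v\|_1=1$ and $\|v-tP^A_\xi\|_1\le1/2$, with $t\ge0$, imply $2c_0\le t\le C_0$. Let $\theta,\delta,C_1$ be as in Lemma \ref{flat}, and put $\sigma_*=c_0\min\{\delta,1/C_1\}$. Fix $\sigma\le1/2$ with $\sigma\sum_j\theta^{j/4}\le\sigma_*/2$. Take $\delta_1$ and $R$ from Lemma \ref{dich}, and let $\ve_2=\min\{\ve_1,\delta,\delta_1\}$. Finally choose $H\ge1/\delta_1$, depending also on $\gamma$, so large that $\|u\|_r<Hr^\gamma$ for $1/R\le r\le1$ and that the numbers
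\[
\eta_j=\sigma\theta^{j/4}+(\delta H)^{-1}\theta^{j(\gamma-1/2)},\qquad j\ge0,
\]
have sum at most $\sigma_*$. Note that $\theta^{1/4}\eta_j\le\eta_{j+1}$ and $\eta_j\le C\theta^{j(\gamma-1/2)}$.

\emph{Step 2: the first slow scale.} If $\|u\|_r\le Hr^\gamma$ for all $r\le1$, we take $t=0$. Otherwise let $r_0<1/R$ be the largest radius with $\|u\|_{r_0}=Hr_0^\gamma$, and put $v(x)=u(r_0x)/(Hr_0^{1+\gamma})$. By \eqref{scale}, $v\in\Sc(A,1/H,R)$, $\|v\|_1=1$, and $\|v\|_r\le r^{3/4}$ for $1\le r\le R$. Lemma \ref{dich} gives $\|v-t_0P^A_{\xi_0}\|_1\le\sigma$, with $2c_0\le t_0\le C_0$.

\emph{Step 3: iteration.} Starting from $b_0=0$ and $\ell_0=0$, we construct $t_j\ge c_0$, $\xi_j$, $b_j$ and $\ell_j\in\Lc_A$ with
\[
\|v-t_jP^A_{\xi_j,b_j}-\ell_j\|_{\theta^j}\le\eta_j\theta^{j/2},\qquad |b_j|\le\theta^j/2 .
\]
Suppose these are given for some $j$. The map $\theta^{-3j/2}v(\theta^jx)$ belongs to $\Sc(A,\delta\eta_j,1)$ by \eqref{scale}, and $\eta_j\le\delta c_0\le\delta t_j$. So Lemma \ref{flat} applies to it with $\ve=\eta_j$. Scaling back, we obtain the parameters for $j+1$, and
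\[
|t_{j+1}-t_j|+t_j|\xi_{j+1}-\xi_j|+t_j\theta^{-j}|b_{j+1}-b_j|+\theta^{-j/2}\|\ell_{j+1}-\ell_j\|_{\theta^j}\le C_1\eta_j .
\]
In particular $t_{j+1}\ge t_0-C_1\sigma_*\ge c_0$, which closes the induction.

Summing these bounds, we see that $(t_j,\xi_j,b_j,\ell_j)$ converges to some $(t_\infty,\xi,0,\ell)$, and that
\[
|t_j-t_\infty|+|\xi_j-\xi|+\theta^{-j}|b_j|+\theta^{-j/2}\|\ell_j-\ell\|_{\theta^j}\le C\theta^{j(\gamma-1/2)} .
\]
By Lemma \ref{profile} and homogeneity, $\|v-t_\infty P^A_\xi-\ell\|_r\le Cr^\gamma$ for $r\le1$. Here $\ell=0$, because $\|v\|_r\to0$. With $t=Hr_0^{\gamma-1/2}t_\infty$, this is the desired estimate for $r\le r_0$. For $r\ge r_0$, both $\|u\|_r$ and $\|tP^A_\xi\|_r$ are at most $CHr^\gamma$.
\end{proof}

\section{Proofs of the main results}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{local}]
We take $\ve_0=\ve_2$. By Proposition \ref{holder}, $u\in C^{1,2/5}(\overline{B_{7/8}^+})$.

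\emph{Step 1: freezing the coefficients.} For $y\in\overline{B_{3/4}^+}$, let $S_y$ and $A_y$ be the values of $S$ and $D_MS$ at $(y,u(y),\n u(y))$. Let $L_y$ be the first order Taylor polynomial of $u$ at $y$. We have $|\n u(x)-\n u(y)|^2\le C|x-y|^{4/5}$ and $\gamma\le\min\{\alpha,4/5\}$. So \eqref{H1} and \eqref{H2} give
\begin{equation}\label{freeze}
S(x,u,\n u)=S_y+A_y\n(u-L_y)+O(|x-y|^\gamma),\qquad |A_y-A_0|\le\ve_2 .
\end{equation}
Moreover $f$ is bounded in $B_{7/8}^+$.

\emph{Step 2: free boundary points.} Let $y\in\Gamma\cap B_{3/4}'$. Since $u^N\ge0$ on $B_1'$ and $u^N(y)=0$, the trace of $L_y^N$ is zero. The continuous function $S(x,u,\n u)e_n$ vanishes on $B_{7/8}'\cap\{u^N>0\}$, because there \eqref{VI} is an equation. Hence $S_ye_n=0$, and the constant matrix $S_y$ does not contribute to \eqref{VI}. By \eqref{freeze}, the map $(u-L_y)(y+\cdot)$ belongs to $\Sc(A_y,C,1/8)$. After a fixed rescaling, Proposition \ref{expansion} provides $t(y)\in[0,C]$ and $\xi(y)$ such that
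\begin{equation}\label{exp}
\big\|u-L_y-t(y)P^{A_y}_{\xi(y)}(\cdot-y)\big\|_{y,r}\le Cr^\gamma,\qquad r\le1/8 .
\end{equation}
In particular $\Phi_u(y,r)\le Cr^{1/2}$.

\emph{Step 3: all other points.} Let $x_0\in B_{5/8}'$ and $d=\min\{\operatorname{dist}(x_0,\Gamma),1/16\}$. For $d\le r\le1/16$ we have $\Phi_u(x_0,r)\le Cr^{1/2}$. This is trivial if $d=1/16$, and otherwise it follows from Step 2 at the nearest point of $\Gamma$.

If $d>0$, then on $B_d'(x_0)$ the function $u^N$ is either everywhere positive or identically zero. Accordingly \eqref{VI} is an equation for the test functions of the free problem or of the slip problem. By \eqref{freeze} and Lemma \ref{lin}(ii), for $r\le d$,
\[
\Phi_u(x_0,r)\le C(r/d)^\gamma\Phi_u(x_0,d)+Cr^\gamma\le Cr^{1/2}.
\]
For an interior centre we argue in the same way, with $d$ its height (or a fixed radius, if the height is large), using the interior problem and the bound just obtained at its projection. Campanato's criterion gives $u\in C^{1,1/2}(\overline{B_{1/2}^+})$.

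\emph{Step 4: the free boundary.} Put $g_{\xi,b}=(x\cdot\xi-b)_+^{3/2}$. By \eqref{exp} and the trace inequality, for $y\in\Gamma\cap B_{1/2}'$,
\begin{equation}\label{gapexp}
\big\|r^{-3/2}u^N(y+r\,\cdot)-t(y)g_{\xi(y),0}\big\|_{L^2(B_1')}\le Cr^{\gamma-1/2}.
\end{equation}
For small $r$ these rescalings are uniformly Lipschitz, by Step 3, so they converge uniformly. Hence $y$ is regular if and only if $t(y)>0$.

Next, for $t,t'\ge0$ and $|b|,|b'|\le1/2$,
\begin{equation}\label{bilip}
\|tg_{\xi,b}-t'g_{\xi',b'}\|_{L^2(B_1')}\ge c\big(|t-t'|+\max\{t,t'\}(|\xi-\xi'|+|b-b'|)\big).
\end{equation}
To see this we may assume $t'\le t=1$. If \eqref{bilip} failed along a sequence, the two sets of parameters would have the same limit, because a nonzero function $tg_{\xi,b}$ determines its parameters. The difference quotients would then converge to a vanishing nontrivial combination of $s_+^{3/2}$, $(x\cdot\dot\xi)s_+^{1/2}$ and $s_+^{1/2}$, where $s=x\cdot\xi-b$ and $\dot\xi\perp\xi$. This is impossible.

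Let $y,z\in\Gamma\cap B_{1/2}'$ be close to each other and put $r=4|y-z|$. We apply \eqref{gapexp} at $y$ with radius $r$ and at $z$ with radius $2r$. By \eqref{bilip},
\[
|t(y)-t(z)|+\max\{t(y),t(z)\}\Big(|\xi(y)-\xi(z)|+\frac{|(z-y)\cdot\xi(z)|}{|z-y|}\Big)\le C|y-z|^{\gamma-1/2}.
\]
So $t$ is continuous on $\Gamma$, and the regular set is relatively open. Near a regular point $y$, Whitney's extension theorem gives a function $\Xi\in C^{1,\gamma-1/2}(\R^{n-1})$ with $\Xi=0$ and $\n\Xi=\xi$ on $\Gamma$.

In a suitable neighbourhood of $y$, the sets $\{\Xi>0\}$ and $\{\Xi<0\}$ are connected and do not meet $\Gamma$. On each of them $u^N$ is either positive or identically zero. It is positive on the first, by the uniform convergence in \eqref{gapexp}. Suppose it were positive on the second. Then by \eqref{freeze} and \eqref{exp} the blowup $t(y)P^{A_y}_{\xi(y)}$ would have zero traction on $\{x\cdot\xi(y)<0\}$, contrary to \eqref{Ptrace}. Hence $\Gamma=\{\Xi=0\}$ near $y$.
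\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Choose coordinates with $x_0=0$ and $\nu(0)=-e_n$. By Lemmas \ref{rediso} and \ref{redrad}, $A_0=\C_0$ is reducible. Let $\ve=\ve_0/2$, with $\ve_0$ from Theorem \ref{local}.

Write $\Sigma$ near $0$ as a graph $x_n=\psi(x')$, and put $X(y)=(y',y_n+\psi(y'))$. Then $DX(0)=I$ and $\det DX=1$. Let $O(y')$ be a $C^{1,\alpha}$ field of orthogonal matrices with $O(0)=I$ and last row $-\nu$. Regarding $g$ as a function of $y'$, set
\[
v(y)=O(y')\,u(X(y))+g(y')e_n .
\]
On $\{y_n=0\}$ the last component of $v$ is the gap. In terms of $v$, the energy density $\frac12\C\n u:\n u-f\cdot u$ is a polynomial of degree two in $(v,\n v)$. Its coefficients are $C^{0,\alpha}$, except for those which involve $f$; these are bounded and do not multiply $\n v$. Its second derivative in $\n v$ at $y=0$ is $\C(0)$.

Thus \eqref{sig} takes the form \eqref{VI} in a small half-ball, with $S$ affine in $(z,M)$. Conditions \eqref{H1} and \eqref{H2} hold there, with $\mathcal D_1=\R^n$ and $\mathcal D_2=\R^{n\times n}$. They are preserved by the rescaling $v(ry)/r$, $r\le1$. Theorem \ref{local} applies, and undoing the change of variables proves both theorems.
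\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We take $A_0=\C_0$ and use the same coordinates and the same map $X$, which is now $C^{1,\alpha}$. Let $z_0=\phi(0)$ and normalize $|\n G(z_0)|=1$. On $\Sigma$ we have $G(\phi(x))\ge0=G(z_0)$ and $\phi(x)-z_0=x+O(\ve|x|)$. Hence $\n G(z_0)=\pm e_n+O(\ve)$. With the same sign, put $\Theta(z)=(\pm z',G(z))$. This is a $C^2$ diffeomorphism near $z_0$, and $D\Theta(z_0)=\pm I+O(\ve)$.

The map $v=\Theta\circ\phi\circ X$ satisfies $v^n\ge0$ on $\{y_n=0\}$. It is an equilibrium for the density
\[
\widetilde W(y,z,M)=W\big(X(y),\,D\Theta^{-1}(z)\,M\,DX(y)^{-1}\big)-f(X(y))\cdot\Theta^{-1}(z).
\]
Differentiating along $v+\tau\vf$, $\tau\downarrow0$, we obtain \eqref{VI} in a small half-ball for Lipschitz $\vf$, with $S=D_M\widetilde W$ and with the bounded function $D_z\widetilde W(y,v,\n v)$ in place of $f$. By density it holds for all admissible $\vf$ in a smaller half-ball.

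Let $\mathcal D_1$ be a small closed ball around $v(0)$, and let $\mathcal D_2$ be the closed ball of radius $C\ve$ around $\pm I$. These contain the values of $v$ and $\n v$ near $0$. On these sets $D_MS$ is within $\ve_0$ of $\C_0$, provided that $\ve$, $\mathcal D_1$ and the half-ball are small. The remaining conditions in \eqref{H1} and \eqref{H2} hold because $W\in C^3$, $G\in C^2$ and $X\in C^{1,\alpha}$. After rescaling, Theorem \ref{local} gives the result.
\end{proof}

\begin{rmrk}\label{two}
Theorems \ref{main1} and \ref{main2} extend to two different bodies in frictionless contact along $\Sigma$, with the constraint $(u_1-u_2)\cdot\nu\le g$. Flatten $\Sigma$, reflect the second body onto the first, and change the $N=2n$ unknowns linearly so that the last one is the gap. If the two reference tensors have the constant symbols $m_1$ and $m_2$, then by \eqref{mdef} the combined tensor has the constant symbol $(m_1^{-1}+m_2^{-1})^{-1}$. It is reducible by Lemma \ref{redrad}, and Theorem \ref{local} applies as above.
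\end{rmrk}

\end{document}
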